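\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{proof}{\medskip\noindent{\it Proof}:\ }{\hfill$\square$\medskip}

\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\U{{\rm U}}
\def\w{\wedge}
\def\eps{\varepsilon}
\def\dv{\mathop{\rm div}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}

\title{Associative 3-folds with One Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article constructs associative 3-folds which are invariant under a
single circle action. They lie in $\R^7$ or, more generally, in
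$X\times\R^3$, where $X$ is a \emph{Gibbons--Hawking space}. The main
result is that every closed polygon in $\R^3$ whose vertices are centres
of $X$, and whose open edges contain no centres, gives associative
currents with one cylindrical end for each edge. There is at least one
for each conformal type of disc with the corresponding number of marked
boundary points. Under convexity hypotheses they are smooth and embedded.
The same method gives embedded, asymptotically conical associative
3-folds in $\R^7$ with arbitrarily many planar ends.

Lotay \cite{Lotay} used groups with 2-dimensional orbits to reduce the
associative condition to ordinary differential equations. For a circle
action, Joyce \cite[\S6]{Joyce2} reduced it to the equation for
$J$-holomorphic curves in $\R^6$, where $J$ is singular along an $\R^3$.
He conjectured that these curves behave like ordinary holomorphic curves
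with Lagrangian boundary \cite[Conjecture 6.3]{Joyce2}, as his work on the
special Lagrangian (SL) case \cite{Joyce1} suggests.

Donaldson and Scaduto \cite{DS} proposed that associative 3-folds in
collapsing K3 fibrations are described by graphs, and that each vertex is
modelled on an associative 3-fold with cylindrical ends. Esfahani and Li
\cite{EL} constructed these models when the centres are the vertices of a
\emph{planar} convex polygon, and uniqueness was studied in \cite{BEL}.
In that case the 3-folds are SL and are governed by a real
Monge--Amp\`ere equation. Four or more centres are generally not coplanar,
and then that reduction is unavailable. To our knowledge there has been no
existence theorem for non-planar polygons.

Section \ref{s2} reduces the problem to a system in which all three
unknowns satisfy the \emph{same scalar} elliptic equation. Section
\ref{s3} contains the analysis. The key results are an estimate which is
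uniform up to the singular locus (Proposition \ref{energy}) and a
smoothness criterion there (Proposition \ref{cone}).

Sections \ref{s4} and \ref{s5} contain the main theorems. Theorem
\ref{main} treats arbitrary polygons, Theorem \ref{smooth} gives
smoothness and embeddedness, and Theorem \ref{flat} gives the examples in
$\R^7$.

Section \ref{s6} has two further applications. The first is a model for a
graph passing through a four-valent vertex, which is one of the
degenerations listed in \cite{DS}. The second solves the Dirichlet problem
for Joyce's singular $J$ on the disc.

\begin{remark}[Notes]
\begin{itemize}\item[]
\item[(a)] We do not prove uniqueness, nor that the singular set is finite
when convexity fails. Thus we establish existence and compactness
statements of the kind Joyce predicts, but not his whole conjecture. We
make no claims about compact K3 surfaces.
\item[(b)] Standard scalar elliptic theory \cite{GT} is used freely. The
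letter $C$ denotes a positive constant which may change from line to line.
\end{itemize}
\end{remark}

\section{Associative 3-folds with a circle action}\label{s2}

\subsection{Gibbons--Hawking spaces}

\begin{dfn}
Let $P=\{p_1,\ldots,p_m\}\subseteq\R^3$ be a nonempty set of
\emph{centres}, let $c\geq0$, and set
$$V(u)=c+\sum_{j=1}^m\frac{1}{2|u-p_j|},\qquad a=V^{1/2}.$$
Take the circle bundle over $\R^3\setminus P$ with a connection $\theta$
such that $d\theta=-{*dV}$, and add a point over each centre. This gives a
complete hyperk\"ahler 4-manifold $X$ with metric $V^{-1}\theta^2+V|du|^2$
and K\"ahler forms $\omega_i=\theta\w du_i+V\,du_j\w du_k$, for $(i,j,k)$
cyclic. On $M=X\times\R^3$, with coordinates $y$ on the second factor,
$$\varphi=dy_1\w dy_2\w dy_3-\sum_i dy_i\w\omega_i$$
is a torsion-free ${\rm G}_2$-structure. A 3-fold or integral current
calibrated by $\varphi$ is called \emph{associative} \cite{HL}. We write
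$L=P\times\R^3$ for the fixed locus of $\U(1)$ in $M$.
\end{dfn}

Near the point over a centre $p$, the space $X$ has smooth coordinates
${\bf z}\in\C^2$ in which $\U(1)$ acts by scalar multiplication and
$u-p=\mu({\bf z})$. Here $\mu$ is the quadratic Hopf map, with
$|\mu({\bf z})|=\frac12|{\bf z}|^2$. If $P=\{0\}$ and $c=0$, then $M$ is
flat $\R^7$ with the circle action of \cite[\S6]{Joyce2}.

\subsection{The reduced equations}

Let $\Sigma$ be a Riemann surface with local coordinate $\xi+i\eta$. The
\emph{lift} of a map $(u,y):\Sigma\to(\R^3\setminus P)\times\R^3$ is the
pull-back of the circle bundle to $\Sigma$, with its natural map to $M$.
For $\R^7$ the next result is Joyce's reduction.

\begin{prop}\label{reduce}
Suppose that $dy=-a(u)\,{*du}$; that is,
\begin{equation}\label{CR}
y_\xi=a(u)\,u_\eta,\qquad y_\eta=-a(u)\,u_\xi.
\end{equation}
Then the lift of $(u,y)$ is associative wherever $du\neq0$, and its volume
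is $2\pi\int a|\nabla u|^2$. Away from $L$, every $\U(1)$-invariant
associative 3-fold arises in this way.
\end{prop}

\begin{proof}
The generator $K$ of the action has $|K|=1/a$ and
$\iota_K\varphi=\sum dy_i\w du_i$, and the quotient metric is
$|dy|^2+a^2|du|^2$. So $\iota_K\varphi/|K|$ is the Hermitian form of the
almost complex structure with $(1,0)$-forms $dy_i+ia\,du_i$. By
Wirtinger's inequality, an invariant 3-fold is calibrated exactly when its
quotient is a complex curve, and \eq{CR} is the corresponding
Cauchy--Riemann system. The volume is
$2\pi\int(y_\xi\cdot u_\eta-y_\eta\cdot u_\xi)$.
\end{proof}

Eliminating $y$ gives
\begin{equation}\label{div}
\dv\big(a(u)\nabla u\big)=0.
\end{equation}
So every linear function of $u$ solves the one scalar equation
$\dv(a\nabla f)=0$. We call $g$ \emph{conjugate} to such an $f$ if
$dg=-a\,{*df}$, in which case $\dv(a^{-1}\nabla g)=0$.

\begin{lem}\label{graph}
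Let $\ell,q\in\R^3$ and suppose that $t=\ell\cdot y$ and
$s=\ell\cdot(u-q)$ are local coordinates. If $g$ is conjugate to $f$, then
$$g_t=f_s,\qquad g_s=-Vf_t,\qquad (Vf_t)_t+f_{ss}=0.$$
\end{lem}

\begin{proof}
As $dt=-a\,{*ds}$, we have $*ds=-dt/a$ and $*dt=a\,ds$. Substitute these
in $dg=-a\,(f_t\,{*dt}+f_s\,{*ds})$.
\end{proof}

We shall also use the theorem of Hartman and Wintner \cite{HW}. If $b$ is
smooth and positive, each critical point of a nonconstant solution of
$\dv(b\nabla f)=0$ is isolated and has nonzero index, and the level set
through it is not a 1-manifold.

\section{Constructing solutions}\label{s3}

\subsection{A regularised problem}

We smooth the coefficient and pass to a limit, as Joyce does in
\cite{Joyce1}. For small $\eps>0$ put
$$r_j=\big(|u-p_j|^2+\eps^2\big)^{1/2},\qquad
a_\eps=\Big(c+\eps+\sum_j\frac1{2r_j}\Big)^{1/2}.$$
An \emph{$\eps$-solution} is a smooth solution of \eq{CR} with $a_\eps$ in
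place of $a$. Let $D$ be the open unit disc.

\begin{lem}\label{schauder}
For each smooth $f:\partial D\to\R^3$ there is an $\eps$-solution on
$\bar D$ with $u=f$ on $\partial D$. Its image under $u$ lies in the convex
hull $\mathcal K$ of $f(\partial D)$.
\end{lem}

\begin{proof}
Given a continuous $\tilde u:\bar D\to\mathcal K$, solve the linear problem
$\dv(a_\eps(\tilde u)\nabla u)=0$, $u|_{\partial D}=f$. The maximum
principle, applied to linear functions of $u$, shows that $u$ takes values
in $\mathcal K$. De Giorgi's theorem bounds $u$ in a H\"older norm
independently of $\tilde u$. So $\tilde u\mapsto u$ is continuous and
compact, and has a fixed point by Schauder's theorem. The fixed point is
smooth by bootstrapping, and $y$ exists as $D$ is simply connected.
\end{proof}

\begin{prop}\label{energy}
Let $(u,y)$ be an $\eps$-solution on a disc or half-disc, with $u$ in a
compact set $\mathcal K$. On a half-disc, suppose that $u$ equals a centre
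$q$ along the diameter. For all smooth $\chi$ vanishing near the round
part of the boundary,
\begin{equation}\label{est}
\int\chi^2a_\eps^{5/2}|\nabla u|^2\leq C\int|\nabla\chi|^2,
\end{equation}
where $C$ depends only on $X$ and $\mathcal K$.
\end{prop}

\begin{proof}
Write $a=a_\eps(u)$, which has a positive lower bound independent of
$\eps$. Fix $\delta$ less than a quarter of the distance between any two
centres, and assume $\eps\leq\delta/2$.

Work first where $r=r_j\leq\delta$. There $a^2=\frac1{2r}+A(u)$ with $A$
uniformly smooth, so $\nabla\log a=-\nabla r/(2r)+O(|\nabla u|)$. Since
$\Delta u=-\nabla\log a\cdot\nabla u$ and $r\nabla r=(u-p_j)\cdot\nabla u$,
$$\tfrac12\Delta r^2=|\nabla u|^2+\tfrac12|\nabla r|^2+O(r|\nabla u|^2).$$
Using $|\nabla r|\leq|\nabla u|$, we obtain
\begin{align*}
\Delta r^{3/4}&=\tfrac34r^{-5/4}\big(|\nabla u|^2-\tfrac34|\nabla r|^2
+O(r|\nabla u|^2)\big)\\
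&\geq\tfrac34r^{-5/4}\big(\tfrac14-Cr\big)|\nabla u|^2.
\end{align*}

Let $G=\sum_jg(r_j)$, where $g$ is smooth for $r>0$, equals $r^{3/4}$ for
$r\leq\delta$ and is constant for $r\geq2\delta$. Where all $r_j\geq\delta$,
both $a$ and its derivative in $u$ are bounded. Hence, everywhere,
$$\Delta G\geq C^{-1}a^{5/2}|\nabla u|^2-C|\nabla u|^2,\qquad
|\nabla G|\leq Ca^{5/4}|\nabla u|.$$
The derivative of $G$ with respect to $u$ vanishes at each centre, so
$\nabla G=0$ on the diameter. Let $E$ and $F$ be the integrals on the left
and right of \eq{est}. Multiplying by $\chi^2$ and integrating by parts
gives
$$E\leq C(EF)^{1/2}+C\int\chi^2|\nabla u|^2.$$
Now test \eq{div} with $\chi^2(u-q)$, where on a disc $q$ is any centre:
$$\int\chi^2a|\nabla u|^2\leq C\int|\chi||\nabla\chi|\,a|\nabla u|
\leq C(EF)^{1/2}.$$
Therefore $E\leq C(EF)^{1/2}$, which is \eq{est}.
\end{proof}

\subsection{Passing to the limit}

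\begin{dfn}
Let $\Sigma$ be a connected Riemann surface, each of whose boundary
components is labelled by a centre. The boundary condition is that $u$
equals the label. Let $\Sigma_\nu\subseteq\Sigma$ be open sets which
eventually contain any given compact set. A \emph{limit solution} on
$\Sigma$ is a locally uniform limit of $\eps_\nu$-solutions on such
$\Sigma_\nu$, satisfying the boundary condition, where $\eps_\nu\to0$. We
set $Z=u^{-1}(P)$ and $\Omega=\Sigma\setminus Z$. The \emph{lift} of a
limit solution is the current defined by lifting its restriction to
$\Omega$.
\end{dfn}

Linear functions of $u$ obey the maximum principle for limit solutions,
since this passes to uniform limits.

\begin{prop}\label{limit}
\begin{itemize}\item[]
\item[{\rm(a)}] Take a sequence of $\eps_\nu$-solutions with
$\eps_\nu\to0$, or of limit solutions, on sets $\Sigma_\nu$, satisfying
the boundary condition and with $u$ locally uniformly bounded. After
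translating $y$, a subsequence converges locally uniformly to a limit
solution, and smoothly on $\Omega$.
\item[{\rm(b)}] A limit solution lies in $W^{1,2}_{\rm loc}$, solves
\eq{CR} on $\Omega$, and has $\nabla u=\nabla y=0$ almost everywhere on
$Z$.
\item[{\rm(c)}] Its lift over a compact domain $W$ is a rectifiable
associative current of finite mass. The boundary of this current lies over
the image of the frontier of $W$ in $\Sigma$. In {\rm(a)}, the lifts of
limit solutions over $W$ converge weakly.
\end{itemize}
\end{prop}

\begin{proof}
As $|\nabla y|=a_\eps|\nabla u|$, \eq{est} gives local $L^2$ bounds on
$\nabla u$ and $\nabla y$. The oscillation of a component of $u$ or $y$ on
a disc or half-disc is at most its oscillation on the round part of the
boundary. For $y$ this uses the Neumann condition $y_\eta=0$ on the
diameter. The Courant--Lebesgue lemma therefore gives a uniform local
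modulus of continuity. The Arzel\`a--Ascoli theorem and interior estimates
prove (a) for $\eps_\nu$-solutions, and a diagonal argument proves it for
limit solutions.

By \eq{est}, $\int_Wa_\eps^{1/2}|\nabla y|^2$ is uniformly bounded for the
approximating solutions, while $a_\eps\to\infty$ uniformly on $Z\cap W$.
By weak lower semicontinuity $\nabla y=0$ almost everywhere on $Z$, and
(b) follows.

For (c), let $\varrho=\dist(u,P)^{1/2}$. This is a Lipschitz function on
$M$ near $L$, where it is comparable to $1/a$. The mass of the lift $N$ in
$\{\varrho<2\delta\}$ is
$$2\pi\int_{W\cap\{0<\varrho<2\delta\}}a^{-1}|\nabla y|^2
\leq C\delta\int_{W\cap\{0<\varrho<2\delta\}}|\nabla y|^2=o(\delta).$$
It is also $O(\delta)$ uniformly along a sequence, which with (a) gives
weak convergence. Let $\psi$ be a function of $\varrho$ which vanishes for
$\varrho\leq\delta$, equals $1$ for $\varrho\geq2\delta$ and has
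$|d\psi|\leq C/\delta$. If the 2-form $\alpha$ is supported away from the
image of the frontier, then $N(d(\psi\alpha))=0$ by Stokes' theorem and
$N(d\psi\w\alpha)=o(1)$. Letting $\delta\to0$ gives $N(d\alpha)=0$.
\end{proof}

\subsection{Smoothness at the fixed locus}

\begin{prop}\label{cone}
Let $(u,y)$ be a limit solution with $u(z_0)=q\in P$. Suppose there is a
unit vector $\ell$ such that $s=\ell\cdot(u-q)$ satisfies $|u-q|\leq Cs$
near $z_0$. Put $t=\ell\cdot y$.
\begin{itemize}
\item[{\rm(a)}] If $z_0$ is an interior point, then $u\equiv q$ near $z_0$.
\item[{\rm(b)}] Suppose $z_0\in\partial\Sigma$ and $u\neq q$ at nearby
interior points. Then $(t,s)$ maps a neighbourhood of $z_0$
homeomorphically onto an open subset of $\{s\geq0\}$, and is a
diffeomorphism where $s>0$. The closure of the lift of a small such
neighbourhood is a smooth embedded 3-fold near the image of $z_0$.
\end{itemize}
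\end{prop}

\begin{proof}
Near $z_0$ the function $\beta=sV$ lies between two positive constants.
Let $h=s^{1/2}$ and $b=2\beta^{1/2}$, with $b=1$ on $Z$. By Proposition
\ref{limit}(b), $h\in W^{1,2}$ and $dt=-b\,{*dh}$ almost everywhere. So $h$
is a nonnegative solution of the uniformly elliptic equation
$\dv(b\nabla h)=0$, and Harnack's inequality gives (a).

For (b), the map $t+ih$ is quasiregular on a half-disc and real on the
diameter, so it extends by reflection. By Stoilow factorisation
\cite[\S5.5]{AIM}, it is a holomorphic function composed with a
homeomorphism. Its imaginary part vanishes only on the diameter, so its
local degree at $z_0$ is one and it is a local homeomorphism. The level
sets of $h$ are then 1-manifolds, so $dh\neq0$ where $h>0$ by \cite{HW}.
This proves the claim about $(t,s)$.

Let $f$ be any solution of $\dv(a\nabla f)=0$ with $|f|\leq Cs$, and put
$w=f/s$. Lemma \ref{graph} gives $(\beta w_t)_t+sw_{ss}+2w_s=0$. Setting
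$s=\frac14|x|^2$ for $x\in\R^4$, this becomes
\begin{equation}\label{five}
(\beta w_t)_t+\Delta_xw=0,
\end{equation}
a \emph{uniformly} elliptic equation in $\R^5$. It holds off the axis
$\{x=0\}$. The axis has zero capacity and $w$ is bounded, so $w$ is a weak
solution across it. By De Giorgi's theorem $w$ is H\"older continuous.

Apply this to the components of $n=(u-q)/s$. Since $|n|\geq1$ and
$$\beta=\frac1{2|n|}+sA(q+sn)$$
with $A$ smooth, Schauder estimates show inductively that $n$ is smooth in
$(t,x)$. It is radial in $x$, so by Whitney's theorem on even functions
\cite{Wh} it is smooth in $(t,s)$ up to $s=0$. The same holds for $y$,
because $y_t=n+sn_s$ and $y_s=-\beta n_t$. Choose a smooth $\C^2$-valued
$\gamma(t,s)$ with $\mu(\gamma)=n$. The closure of the lift is
parameterised by
\begin{equation}\label{chart}
(t,\zeta)\longmapsto\big(\zeta\,\gamma(t,|\zeta|^2),\ y(t,|\zeta|^2)\big),
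\qquad\zeta\in\C.
\end{equation}
As $\gamma\neq0$ and $\ell\cdot y=t$, this is an embedding near $\zeta=0$.
\end{proof}

\subsection{Injectivity}

The next two lemmas are versions of standard arguments surrounding the
Rad\'o--Kneser--Choquet theorem; compare \cite{AN}.

\begin{lem}\label{signs}
Let $b$ be smooth and positive on $\bar D$, and let $\mathcal P$ be the
Poisson kernel of $\dv(b\nabla\,\cdot\,)$. Let $z\neq z'$ in $D$ and
$\tau>0$. Then $\mathcal Q=\mathcal P(z,\cdot)-\tau\mathcal P(z',\cdot)$
vanishes identically on no arc. Moreover, $\partial D$ is a union of two
arcs, one possibly empty, with $\mathcal Q\geq0$ on one and
$\mathcal Q\leq0$ on the other.
\end{lem}

\begin{proof}
Let $g$ be the corresponding combination of Green's functions, so that
$\mathcal Q$ is its inward conormal derivative. The first claim follows
from unique continuation. By the maximum principle, each component of
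$\{g>0\}$ contains $z$ and each component of $\{g<0\}$ contains $z'$. These
two sets are thus connected and disjoint. By the Jordan curve theorem,
$\mathcal Q$ cannot have alternating signs at four points.
\end{proof}

\begin{lem}\label{hurwitz}
Let $U_\nu:D\to\R^2$ be injective solutions of
$\dv(b_\nu\nabla U_\nu)=0$, with $b_\nu\to b>0$ and $U_\nu\to U$ smoothly
on compact sets. If $U(D)$ does not lie in a line, then $U$ is an injective
local diffeomorphism.
\end{lem}

\begin{proof}
If $\ell\cdot U$ had a critical point for some $\ell\neq0$, its index would
be nonzero, so $\ell\cdot U_\nu$ would have one for large $\nu$. This
contradicts \cite{HW}, because $U_\nu$ is an open embedding and the level
sets of $\ell\cdot U_\nu$ are 1-manifolds. So $U$ is a local
diffeomorphism. A value taken twice by $U$ would then be taken twice by
$U_\nu$ for large $\nu$.
\end{proof}

\section{Associative 3-folds with cylindrical ends}\label{s4}

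\begin{dfn}\label{poly}
A \emph{polygon} is a cyclic sequence $q_1,\ldots,q_n$ of centres, with
$n\geq3$ and $q_i\neq q_{i+1}$, such that no open edge $(q_i,q_{i+1})$
contains a centre. Vertices may be repeated. Let $\triangle$ be their
convex hull, let $e_i$ be the unit vector along $q_{i+1}-q_i$, and let
$S_i\subseteq X$ be the 2-sphere over $[q_i,q_{i+1}]$.

A \emph{marked disc} is $\bar D$ with distinct points
$z_1,\ldots,z_n\in\partial D$ in anticlockwise order. Write
$\dot D=\bar D\setminus\{z_1,\ldots,z_n\}$, and let $I_i$ be the open arc
from $z_{i-1}$ to $z_i$. A \emph{solution for the polygon} is a limit
solution on $\dot D$ with $u$ bounded and $u=q_i$ on $I_i$.
\end{dfn}

We first identify the solutions on a strip. Let $q\neq q'$ be centres with
no centre between them, and write $q'-q=\lambda e$ with $\lambda>0$ and
$|e|=1$. The function
$$H(\sigma)=\int_0^\sigma a(q+\sigma'e)\,d\sigma'$$
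is finite and strictly increasing on $\R$. Put $\kappa=H(\lambda)$.

\begin{lem}\label{strip}
Let $(u,y)$ be a limit solution on $\R\times[0,1]$ with $u$ bounded, $u=q$
on $\eta=0$ and $u=q'$ on $\eta=1$. Then, up to a translation of $y$,
$$u=q+H^{-1}(\kappa\eta)\,e,\qquad y=\kappa\xi\,e.$$
Its lift is the product of $\R e$ and the sphere over $[q,q']$, with
multiplicity one.
\end{lem}

\begin{proof}
Let $v$ be the component of $u-q$ perpendicular to $e$. It vanishes on both
sides of the strip. Take a cut-off $\chi(\xi)$ equal to $1$ on $[-T,T]$ and
supported in $[-T-1,T+1]$. For the approximating solutions, testing the
equation with $\chi^2v$ and using \eq{est} gives
$$\int\chi^2a_\eps|\nabla v|^2\leq
C\int_{T\leq|\xi|\leq T+1}a_\eps|\nabla u|\leq C,$$
with $C$ independent of $T$. So $\nabla v\in L^2$ on the whole strip. The
translates of $v$ are equicontinuous, so $v\to0$ uniformly as
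$|\xi|\to\infty$. By the maximum principle, $v=0$.

Write $u=q+\sigma e$. By Proposition \ref{limit}(b), the part of $y$
perpendicular to $e$ is constant. Also $H(\sigma)\in W^{1,2}_{\rm loc}$, as
one sees by truncating $H'$, with gradient $a\nabla\sigma$ on $\Omega$ and
zero almost everywhere on $Z$. Hence $e\cdot y+iH(\sigma)$ is holomorphic.
Its imaginary part is bounded with boundary values $0$ and $\kappa$, so it
equals $\kappa\eta$.
\end{proof}

\begin{thm}\label{main}
For every Gibbons--Hawking space, polygon and marked disc, there is a
solution for the polygon. For any such solution, $u$ takes values in
$\triangle$, and the lift is a $\U(1)$-invariant associative locally
integral current $N$ in $X\times\R^3$ with $\partial N=0$.

Outside a compact set, $N$ is a sum of $n$ smooth ends. The $i$th end is a
multiplicity one graph over a translate of $S_i\times\R^+e_i$, and it
converges to that cylinder exponentially with all derivatives.
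\end{thm}

\begin{proof}
Let $f_\eps:\partial D\to\R^3$ be smooth, equal to $q_i$ on $I_i$ away from
the $\eps$-neighbourhoods of the marked points, and running monotonically
along $[q_i,q_{i+1}]$ near $z_i$. Lemma \ref{schauder} and Proposition
\ref{limit}(a) give a solution for the polygon.

Now take any solution. Identify a neighbourhood of $z_i$ conformally with
$[0,\infty)\times[0,1]$, so that $I_i$ is $\eta=0$ and $I_{i+1}$ is
$\eta=1$. Use the notation above with $q=q_i$ and $q'=q_{i+1}$. By
Proposition \ref{limit}(a), the translates by $\xi\mapsto\xi+T$ converge as
$T\to\infty$ to the solution in Lemma \ref{strip}, after translating $y$.
In particular $u$ approaches the edge, so $u(\dot D)\subseteq\triangle$ by
the maximum principle. Also $e\cdot y$ increases by $\kappa+o(1)$ per unit
length in $\xi$. So $y$ is proper, and Proposition \ref{limit}(c) shows
that $N$ is a well-defined current without boundary.

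Let $N_i$ be the lift of the half-strip. Its translates converge weakly to
the cylinder with multiplicity one. They are calibrated, so their masses
converge too, and by Allard's theorem \cite{Allard} the convergence is
smooth.

Put $t=e\cdot y$ and $\sigma=e\cdot(u-q)$. Let $v$ and $y^\perp$ be the
parts of $u-q$ and $y$ perpendicular to $e$. Smooth invariant functions on
the cylinder are smooth functions of $(t,\sigma)$ by \cite{Wh}. So for
large $t$ the quotient of $N_i$ is the graph of functions $v$ and $y^\perp$
which are smooth on $[t_0,\infty)\times[0,\lambda]$. Moreover $v$, and all
derivatives of $v$ and $y^\perp$, tend to zero as $t\to\infty$. Over the
poles of $S_i$ the graph consists of fixed points, so $v=0$ at
$\sigma=0,\lambda$. Hence $V$ is comparable to
$1/\big(\sigma(\lambda-\sigma)\big)$, and Hardy's inequality gives
$\int V|v|^2d\sigma\leq C\int|v_\sigma|^2d\sigma$. By Lemma \ref{graph}
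and integration by parts,
$$E(T):=\int_{t\geq T}\big(V|v_t|^2+|v_\sigma|^2\big)
=-\int_{t=T}Vv\cdot v_t\,d\sigma\leq-CE'(T).$$
So $E$ decays exponentially. Since $y^\perp_t=v_\sigma$ and
$y^\perp_\sigma=-Vv_t$, interpolation with the derivative bounds shows that
$v$ and $\nabla y^\perp$ decay exponentially with all derivatives. Thus
$y^\perp$ converges exponentially to a constant. The result follows, using
\eq{chart} near the poles.
\end{proof}

We say that a polygon has a \emph{convex projection} if some affine map
$\varpi:\R^3\to\R^2$ sends $q_1,\ldots,q_n$ to the vertices of a convex
$n$-gon, in order. Every triangle has one. So does every non-planar
quadrilateral: project along the line joining the midpoints of its
diagonals.

\begin{thm}\label{smooth}
Suppose that each $q_i$ is a vertex of $\triangle$ and that $\triangle$
contains no other centres.
\begin{itemize}
\item[{\rm(a)}] The lift $N$ of any solution for the polygon is
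parameterised by a smooth proper map from $\mathcal S^3$ minus $n$ points.
This map is an immersion away from finitely many $\U(1)$-orbits.
\item[{\rm(b)}] If the polygon has a convex projection, then for the
solutions constructed in Theorem \ref{main} this map is an embedding.
\end{itemize}
\end{thm}

\begin{proof}
Each $q_i$ is a vertex of a polytope containing the image of $u$, so the
hypothesis of Proposition \ref{cone} holds at $q_i$. By part (a) of that
result, $u^{-1}(q_i)\cap D$ is open and closed in $D$. It is empty because
$u$ is not constant, so $\Omega=D$. By part (b), the circle bundle over $D$
extends to a smooth 3-manifold in which the circles collapse over the arcs
$I_i$. This manifold is $\mathcal S^3$ minus $n$ points.

The map to $M$ is an immersion near the fixed points. Far along an end, the
half-strip maps holomorphically to the quotient of $N_i$. As $N_i$ has
multiplicity one, this map has no branch points there. The remaining zeros
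of $du$ lie in a compact subset of $D$ and are isolated by \cite{HW}. This
proves (a).

For (b), let $u_\eps$ be the approximating solutions and let $z\neq z'$ in
$D$. Apply Lemma \ref{signs} with $b=a_\eps(u_\eps)$ and $\tau=1$. The
curve $\varpi f_\eps$ runs once around a convex polygon. So there is a
nonconstant affine function $\Lambda$ on $\R^2$ with
$\mathcal Q\cdot\Lambda(\varpi f_\eps)\geq0$: its zero line passes through
the images of the endpoints of the two arcs, and is a supporting line if
these coincide. This product is not identically zero, so
$$\Lambda\big(\varpi u_\eps(z)\big)-\Lambda\big(\varpi u_\eps(z')\big)
=\int_{\partial D}\mathcal Q\cdot\Lambda(\varpi f_\eps)>0.$$
Thus $\varpi u_\eps$ is injective on $D$. By Lemma \ref{hurwitz},
$\varpi u$ is an injective local diffeomorphism on $D$. On the arcs $I_i$
the map $u$ takes distinct values, none of which it takes in $D$. Along
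each arc, the coordinate $t$ of Proposition \ref{cone} is strictly
monotone. So our map is a proper injective immersion.
\end{proof}

\begin{remark}
If the polygon is planar then $u$ and $y$ lie in parallel planes, and $N$
is SL in $X\times\R^2$ as in \cite{EL}. Otherwise the $e_i$ span $\R^3$,
so $N$ lies in no such slice. In case (b) the marked disc is the conformal
type of $N/\U(1)$. Distinct points in the $(n-3)$-dimensional moduli space
of marked discs therefore give distinct associative 3-folds.
\end{remark}

\section{Associative 3-folds in $\R^7$ with planar ends}\label{s5}

Now let $P=\{0\}$ and $c=0$, so that $M=\C^2\times\R^3$. For $v\neq0$,
$$\Pi_v=\big\{({\bf z},tv):\ \mu({\bf z})\in[0,\infty)\,v,\ t\in\R\big\}$$
is an associative 3-plane. If $v$ and $v'$ are not parallel, $\Pi_v$ and
$\Pi_{v'}$ meet only at $0$. Two such planes are joined by a Lawlor neck
\cite{Lawlor}. The next theorem joins any number of them.

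\begin{thm}\label{flat}
Let $k\geq3$, let $\ell$ be a unit vector, and let $v_1,\ldots,v_k$ be
distinct vectors with $\ell\cdot v_j=1$. For every disc with $k$ marked
points and all $\lambda_1,\ldots,\lambda_k>0$, there is a limit solution on
$\dot D$ with $u(0)=\sum\lambda_jv_j$ whose lift $N\subseteq\R^7$ has the
following properties.
\begin{itemize}
\item[{\rm(a)}] $N$ is associative and is parameterised by a smooth proper
map from $\mathcal S^3$ minus $k$ points, which is an immersion away from
finitely many orbits.
\item[{\rm(b)}] The $j$th end is a graph over a translate of $\Pi_{v_j}$,
decaying like $R^{-2}$ in the distance $R$ from the origin.
\item[{\rm(c)}] If $v_1,\ldots,v_k$ are the vertices of a convex $k$-gon,
in order, then $N$ is embedded and lies in no hyperplane of $\R^7$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Existence.} Let $\psi_j\geq0$ be a nonzero smooth function on
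$\partial D$ supported within distance $\eps$ of $z_j$. Given
$\tilde u\in C^0(\bar D,\R^3)$, let $f_j$ solve
$\dv(a_\eps(\tilde u)\nabla f_j)=0$, with boundary values the multiple of
$\psi_j$ for which $f_j(0)=\lambda_j$. The coefficient lies between
positive constants depending only on $\eps$. By the H\"older and Harnack
estimates, $\tilde u\mapsto\sum f_jv_j$ is a compact map with bounded
image. A fixed point is an $\eps$-solution $u$.

Let $s=\ell\cdot u=\sum f_j$, so $s\leq|u|\leq Cs$. The function
$h_\eps=\int_0^sa_\eps(\sigma\ell)\,d\sigma$ solves
$\dv(b\nabla h_\eps)=0$, where $b=a_\eps(u)/a_\eps(s\ell)$ lies in
$[C^{-1},1]$. It is nonnegative, bounded at $0$, and zero on $\partial D$
away from the marked points. Near a boundary arc on which it vanishes, such
a solution is bounded by a multiple of its value at an interior point
\cite{CFMS}. So $h_\eps$, and hence $u$, is locally bounded on $\dot D$
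uniformly in $\eps$.

We obtain a limit solution with $u=0$ on the arcs and $u(0)\neq0$. By
Proposition \ref{cone}, $u\neq0$ in $D$ and the lift is smooth over the
arcs. Passing to a subsequence, we have $u=\sum f_jv_j$, where
$\dv(a\nabla f_j)=0$, $0\leq f_j\leq s$ and $f_j(0)=\lambda_j$. The maximum
principle for the approximating solutions shows that $f_j$ is bounded near
$z_i$ for $i\neq j$.

\emph{Ends.} Put $t=\ell\cdot y$. By reflection, $t+is^{1/2}$ is
quasiregular on a punctured disc about $z_i$. Factorise it through a
quasiconformal map which commutes with the reflection. The holomorphic
factor has positive imaginary part on the upper half-disc and negative
imaginary part on the lower one. Its singularity is therefore removable or
a simple pole. If it is removable, then $s\to0$ at $z_i$.

At a pole, $(t,s)$ are coordinates near infinity in the half-plane
$s\geq0$. Each $w_j=f_j/s$ is then a bounded solution of \eq{five} outside
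a ball in $\R^5$. Such a solution has a limit at infinity \cite{Moser}. For
$j\neq i$ the limit is zero, because $w_j\leq C/s$. The Green's function of
\eq{five} is comparable to $R^{-3}$, where now $R=|(t,x)|$ \cite{LSW}. The
maximum principle and rescaled interior estimates give
\begin{equation}\label{decay}
\nabla^lw_j=O(R^{-3-l})\qquad\text{for $j\neq i$ and $l\geq0$.}
\end{equation}
In particular $f_j=sw_j\to0$ at $z_i$.

So in either case $f_j$ tends to zero at every boundary point except
possibly $z_j$. Since $f_j(0)>0$, the maximum principle forces $z_j$ to be
a pole.

Let $g_j$ be conjugate to $f_j$, normalised so that $y=\sum g_jv_j$. By
Lemma \ref{graph},
\begin{equation}\label{conj}
\partial_tg_j=w_j+\tfrac12x\cdot\nabla_xw_j,\qquad
\nabla_xg_j=-\tfrac12\beta\,(\partial_tw_j)\,x.
\end{equation}
Near $z_i$, for $j\neq i$, \eq{decay} shows that $g_j$ is a constant plus
$O(R^{-2})$. As $\sum g_j=t$ and $\sum w_j=1$, we obtain
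$$y=tv_i+{\rm const}+O(R^{-2}),\qquad u/s=v_i+O(R^{-3}).$$
With \eq{chart}, this proves (b). Part (a) now follows as in Theorem
\ref{smooth}.

\emph{Embeddedness.} Convexity has the following consequence. Suppose that
$d_1,\ldots,d_k$ are not all zero, and that the indices split into two
cyclic intervals, one possibly empty, with $d_j\geq0$ on the first and
$d_j\leq0$ on the second. Then
\begin{equation}\label{nonzero}
\textstyle\sum_jd_jv_j\neq0,
\end{equation}
because some linear function is positive on the first group of vertices and
negative on the second.

The map $U=u/s$ takes values in a plane and solves $\dv(as^2\nabla U)=0$.
For the approximating solutions, $U(z)=U(z')$ with $z\neq z'$ would give
$\sum d_jv_j=0$, where $d_j=f_j(z)-\tau f_j(z')$ for some $\tau>0$. Each
$d_j$ is a positive multiple of $\int\mathcal Q\,\psi_j$. By Lemma
\ref{signs} and $k\geq3$, the $d_j$ satisfy the conditions above, which
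contradicts \eq{nonzero}. In the limit $U\to v_j$ at $z_j$, so by Lemma
\ref{hurwitz}, $U$ is an injective local diffeomorphism on $D$.

It remains to consider the arcs, where $u=0$. There $t$ increases
anticlockwise, and $\partial_tg_j=w_j>0$ by \eq{conj} and the strong
maximum principle for \eq{five}. Also $g_j$ extends continuously to $z_i$
for $i\neq j$. So $g_j$ is strictly increasing along
$\partial D\setminus\{z_j\}$. For distinct points $z,z'$ on the arcs,
$d_j=g_j(z')-g_j(z)$ is therefore negative if $z_j$ lies on the
anticlockwise arc from $z$ to $z'$, and positive otherwise. By
\eq{nonzero}, $y(z)\neq y(z')$. Hence $N$ is embedded. Finally, the planes
$\Pi_{v_j}$ span $\R^7$.
\end{proof}

\section{Further results}\label{s6}

\subsection{Four-valent vertices}

A four-valent vertex of a graph can be resolved into two trivalent vertices
joined by an edge. For a tetrahedron of centres, we show that associative
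3-folds interpolate between the two resolutions given by the diagonals of
the quadrilateral.

\begin{thm}
Let $q_1,\ldots,q_4$ be centres spanning a tetrahedron which contains no
other centres. Fix $z_1,z_2,z_3$ and let $z_4$ vary in the open arc
$\mathcal J$ from $z_3$ to $z_1$.
\begin{itemize}
\item[{\rm(a)}] For each compact interval
$\mathcal J'\subseteq\mathcal J$ there is a family of solutions, all with
embedded lifts, which includes one for every $z_4\in\mathcal J'$. The
family is compact and connected for locally uniform convergence on $D$.
\item[{\rm(b)}] As $z_4\to z_1$, any sequence of solutions has a
subsequence which breaks into SL solutions for the triangles $q_2q_3q_4$
and $q_4q_1q_2$, joined by a long cylinder over $[q_2,q_4]$. As
$z_4\to z_3$, the same happens along the diagonal $[q_1,q_3]$.
\end{itemize}
\end{thm}

\begin{proof}
Choose $f_\eps$ to depend continuously on $z_4\in\mathcal J'$, and
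normalise $y(0)=0$. The maps in Lemma \ref{schauder} then form a continuous
family of self-maps of a compact convex set. Browder's theorem
\cite{Browder} says that the fixed points of such a family contain a
continuum projecting onto the parameter interval. By the equicontinuity in
Proposition \ref{limit}, a sequence of these continua with $\eps\to0$ has a
Hausdorff limit, which is again a continuum projecting onto $\mathcal J'$.
Its points are solutions of the type constructed in Theorem \ref{main}, so
Theorem \ref{smooth}(b) gives (a).

For (b), map $D$ conformally to a strip so that $z_4$ and $z_3$ go to its
two ends, and $z_1$ and $z_2$ go to $\xi=\pm T$ on one side. Then
$T\to\infty$ as $z_4\to z_1$. Translate by $\pm T$ and apply Proposition
\ref{limit}(a). The limits are solutions for the two triangles, and they
are planar by Theorem \ref{main}. Translating instead by $T'$, where
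$T-|T'|\to\infty$, gives the cylinder over $[q_2,q_4]$ by Lemma
\ref{strip}. The case $z_4\to z_3$ is the same.
\end{proof}

\subsection{The Dirichlet problem}

We end with a result that needs no convexity. It applies in particular to
Joyce's almost complex structure on $\R^7/\U(1)$.

\begin{thm}
For every smooth $f:\partial D\to\R^3\setminus P$, there is a continuous
map $(u,y)$ on $\bar D$ which is a limit solution on $D$, is smooth near
$\partial D$, and has $u=f$ on $\partial D$. Its lift is an associative
integral current whose boundary is the lift of $(u,y)|_{\partial D}$.
\end{thm}

\begin{proof}
Take the $\eps$-solutions from Lemma \ref{schauder}. Repeat the proof of
Proposition \ref{energy} with $\chi=1$ and with $2\delta$ less than the
distance from $f(\partial D)$ to $P$. Then $\nabla G=0$ on $\partial D$, so
$E\leq C\int|\nabla u|^2$. Let $\tilde f$ be a smooth extension of $f$.
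Testing \eq{div} with $u-\tilde f$ gives
$$\int a_\eps|\nabla u|^2=\int a_\eps\nabla u\cdot\nabla\tilde f
\leq CE^{1/2}.$$
Hence $E\leq C$. By the Courant--Lebesgue lemma and the maximum principle,
the maps $u$ are equicontinuous on $\bar D$. They therefore stay away from
$P$ on a fixed collar of $\partial D$, where boundary regularity gives
uniform smooth bounds. Proposition \ref{limit} completes the proof.
\end{proof}

\end{document}
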